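# Uniqueness and the Harnack inequality for nonnegatively curved Ricci flows without curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete Ricci flow with nonnegative sectional curvature is determined, within that class, by its initial distance function. No upper curvature bound or volume bound is assumed. Hence the Cabezas-Rivas–Wilking flow is unique, and every complete nonnegatively curved 3-manifold has exactly one complete Ricci flow. We also remove the bounded curvature hypothesis from the Harnack inequalities of Hamilton and Brendle. The starting point is a parabolic version of Güneysu's Laplacian cut-off functions.

## 1. Introduction

Cabezas-Rivas and Wilking [CW] constructed a complete Ricci flow from every complete metric of nonnegative complex sectional curvature, written $K^{\mathbb C}\ge0$. This condition implies $\sec\ge0$ and is equivalent to it in dimension three. They also gave a complete 3-dimensional flow with $\sec\ge 0$ whose curvature is unbounded at *every* time. Whether their flows are unique in general has remained open.

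The best previous uniqueness results are these.

- Chen–Zhu [CZ] treat flows of bounded curvature. Kotschwar [K] allows controlled curvature growth for uniformly equivalent metrics.
- Topping [T] settles dimension two.
- Chen [C] treats all complete flows from 3-manifolds with $0\le\sec\le K$.
- Lee [Le] treats flows with $|\mathrm{Rm}|\le\alpha/t$, and all complete flows from uniformly noncollapsed 3-manifolds with $\mathrm{Ric}\ge0$.
- Huang–Peng [HP] treat all complete flows from metrics with $\mathrm{Ric}\ge-K$ and $\mathrm{inj}\ge i_0>0$.
- Flower–Lee–Schulze [FLS] prove Theorem A below under the additional hypothesis that both flows satisfy $|\mathrm{Rm}|\le\alpha/t$ globally.

In dimensions at least three, each of these assumes or first establishes a global curvature estimate. We need none.

Manifolds are connected and without boundary. We write $d_t$ and $B_t$ for distances and balls of $g(t)$, and $R$ for scalar curvature.

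**Theorem A.** *Let $(M,g(t))$ and $(N,\bar g(t))$, $t\in(0,T]$, be complete Ricci flows with $\sec\ge0$. Suppose that $d_t\to d_0$ and $\bar d_t\to\bar d_0$ locally uniformly as $t\downarrow0$. Then every isometry $\Phi:(M,d_0)\to(N,\bar d_0)$ is smooth, and $\Phi^*\bar g(t)=g(t)$ for all $t\in(0,T]$.*

**Corollary B.** *Let $(M^n,g_0)$ be smooth and complete.*

1. *Any two complete Ricci flows with $\sec\ge0$ starting from $g_0$ agree on their common time interval. In particular, if $K^{\mathbb C}(g_0)\ge0$, the flow of [CW] is the only one.*
2. *If $n=3$ and $\sec(g_0)\ge0$, any two smooth complete Ricci flows from $g_0$ agree, with no further assumption.*

For (1), take $\Phi=\mathrm{id}$. Part (2) follows because every complete 3-dimensional flow preserves $\sec\ge0$ [C, Corollary 2.3]. For $n\ge4$ we make no claim about competing flows that fail to have $\sec\ge0$.

**Theorem C.** *Every complete Ricci flow on $(0,T)$ with $K^{\mathbb C}\ge0$ satisfies Brendle's matrix Harnack inequality [B1]. In particular,*
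$$\partial_tR+\frac Rt+2\langle\nabla R,X\rangle+2\,\mathrm{Ric}(X,X)\ge0\qquad\text{for all }X.$$
*If the curvature operator is nonnegative, Hamilton's matrix inequality [H] also holds.*

Hamilton and Brendle assume bounded curvature. In [CW] the trace inequality is obtained for the particular flows constructed there.

**Method and credit.** Güneysu [G] combines the Cheeger–Colding construction [CC] with scaling to obtain, when $\mathrm{Ric}\ge0$, cut-offs with $|\nabla\chi|=O(a^{-1})$ and $|\Delta\chi|=O(a^{-2})$. Comparison geometry bounds the Laplacian on one side only, and solving an equation supplies the other side. We do the same for the heat operator of a Ricci flow (§2). The new side is what we need to preserve semiconvexity without curvature bounds (§3). For bounded curvature, preservation of convexity is due to Ni [N]. Bamler–Zhang [BZ] constructed related cut-offs under a scalar curvature bound.

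The outline of the proof of Theorem A is that of [FLS]: smooth $\Phi$ by a static heat flow, apply the Bamler–Brendle Lipschitz estimate [BB], and compare volumes using heat-evolved Busemann functions. Besides §§2–3, the new steps are a confined harmonic map flow, a degree argument preventing escape to infinity, and an integral estimate identifying the initial map.

## 2. Parabolic cut-off functions

From now on, a *flow* is a complete Ricci flow with $\sec\ge0$. Distances and the volume form are then nonincreasing in time. In §§2–4 flows are smooth on $M\times[s,T]$, and in proofs we take $s=0$. Put $\Box=\partial_t-\Delta_{g(t)}$, and call $v$ *caloric* if $\Box v=0$.

Fix $p\in M$. By [P, Lemma 8.3(a)], $\Box d_t(p,\cdot)$ is bounded below in the barrier sense outside $B_t(p,1)$. The bound depends only on the curvature in these balls. Choose a smooth $\zeta$ with $\zeta=1$ on $[0,1]$, $0\le\zeta'\le1$, and $\zeta'=1$ on $[2,\infty)$. For large $\Lambda$, the function
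$$\rho=\zeta(d_t(p,\cdot))+\Lambda(t-s)\ge1$$
is proper and satisfies $|\nabla\rho|\le1$ and $\Box\rho\ge0$ in the barrier sense. This gives a maximum principle.

**(MP)** *Let $v$ be continuous, with $v\le C\rho$ and $v(\cdot,s)\le0$. If $\Box v\le Cv$ in the barrier sense wherever $v>0$, then $v\le0$.*

Indeed, $\Box\rho^2\ge-2$, so $e^{-Ct}v-\varepsilon e^{3t}\rho^2$ cannot have a positive maximum.

Let $P_{s,t}$ be the minimal heat propagator, obtained as a limit of Dirichlet problems. By (MP), $P_{s,t}1=1$. More generally, $v(t)=P_{s,t}v(s)$ for every caloric $v$ with $0\le v\le C\rho$.

**Lemma 1.** *For bounded continuous $\beta$,*
$$|\nabla P_{s,t}\beta|\le\mathrm{Lip}_{g(s)}\beta,\qquad |\nabla P_{s,t}\beta|\le\frac{\|\beta\|_\infty}{\sqrt{2(t-s)}}.$$

*Proof.* By approximation, assume $\beta$ is smooth. Put $v=P_{0,t}\beta$. Then $\Box v^2=-2|\nabla v|^2$ and $\Box|\nabla v|^2=-2|\nabla^2v|^2$.

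Let $\phi=\eta(\rho/a)$, where $\eta$ is a nonincreasing cut-off. Then $|\nabla\phi|\le C/a$ and $\Box\phi\le C/a^2$, so
$$\Box(\phi^2|\nabla v|^2)\le C_0a^{-2}|\nabla v|^2.$$
Hence both
$$\phi^2|\nabla v|^2+C_0a^{-2}v^2\qquad\text{and}\qquad t\phi^2|\nabla v|^2+(\tfrac12+C_0Ta^{-2})v^2$$
are bounded subsolutions. Apply (MP) and let $a\to\infty$. ∎

**Proposition 2.** *For $a\ge2$ there is $\chi_a\in C_c^\infty(M\times[s,T])$ with $0\le\chi_a\le1$, equal to $1$ on $\{\rho\le a/4\}$, such that*
$$|\nabla\chi_a|\le C/a,\qquad|\Box\chi_a|\le C/a^2.$$
*Here $C$ is an absolute constant.*

*Proof.* Choose $\beta\in C_c^\infty(M;[0,1])$ equal to $1$ on $\{\rho(\cdot,0)\le a\}$, with $|\nabla\beta|\le2/a$. Put $v=P_{0,t}\beta$. Lemma 1 gives $|\nabla v|\le2/a$, and (MP) gives $1-v\le\rho/a$.

We claim that $\{v\ge1/4\}$ is compact. The weight $\omega=(1+d_t(p,\cdot)^2)^n$ is nonincreasing in $t$. By Laplacian comparison, $\Delta\omega\le C_n\omega$ distributionally. The Dirichlet approximations $v_k\ge0$ of $v$ therefore satisfy
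$$\frac d{dt}\int v_k\omega\,d\mathrm{vol}_t\le-\int\langle\nabla v_k,\nabla\omega\rangle\,d\mathrm{vol}_t\le C_n\int v_k\omega\,d\mathrm{vol}_t.$$
Thus $\int v\omega\,d\mathrm{vol}_t$ is bounded on $[0,T]$.

Suppose $v(x,t)\ge1/4$, and let $r=d_t(p,x)$. Then $v\ge1/8$ on $B_t(x,1/8)$. By Bishop–Gromov, this ball has volume at least $(8+8r)^{-n}\mathrm{vol}_tB_t(p,1)$. So the integral is at least $c(1+r)^n$, with $c>0$ independent of $(x,t)$. This bounds $r$ and proves the claim.

Set $\chi_a=\eta(v)$, where $\eta$ increases smoothly from $0$ on $[0,1/4]$ to $1$ on $[3/4,1]$. Then $\Box\chi_a=-\eta''(v)|\nabla v|^2$, and all assertions follow. ∎

## 3. Preservation of semiconvexity

**Proposition 3.** *Let $M$ be noncompact, and let $\beta$ be Lipschitz with compact support. Suppose $\nabla^2\beta\ge-\kappa g(s)$ in the sense of convexity along geodesics, where $\kappa\ge0$. Then*
$$\nabla^2P_{s,t}\beta\ge-\kappa\big(g+2(t-s)\mathrm{Ric}\big).$$

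*Proof.* By Greene–Wu smoothing [GW], with an arbitrarily small increase of $\kappa$, we may assume $\beta$ is smooth. Let $L=\sup|\nabla\beta|$.

Write $\Delta_L$ for the Lichnerowicz Laplacian. Since $\partial_t\mathrm{Ric}=\Delta_L\mathrm{Ric}$, the tensor $k=g+2t\,\mathrm{Ric}\ge g$ solves $\partial_tk=\Delta_Lk$. For any time-dependent vector field $V$ we also have the standard identity (compare [B2, §5])
$$(\partial_t-\Delta_L)\mathcal L_Vg=\mathcal L_{\partial_tV-\Delta V-\mathrm{Ric}(V)}\,g.\tag{1}$$

*A damped Dirichlet problem.* Take $a$ so large that $\chi_a=1$ on $\operatorname{supp}\beta\times[0,T]$. For $\delta\in(0,1)$ put
$$\sigma=\chi_a+\delta,\qquad W=C_1a^{-2}\sigma^{-2}.$$
By Proposition 2, for a large absolute constant $C_1$,
$$(\Box+W)\sigma^3=3\sigma^2\Box\chi_a-6\sigma|\nabla\chi_a|^2+C_1a^{-2}\sigma\ge0,\qquad \sigma^3|\nabla W|\le Ca^{-3}.\tag{2}$$
This uses the *lower* bound on $\Box\chi_a$, which distance cut-offs do not provide.

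Choose a smooth precompact domain $\Omega$ with $\operatorname{supp}\chi_a\subset\Omega\times[0,T]$, and solve
$$\partial_tV=\Delta V+\mathrm{Ric}(V)-WV,\qquad V(0)=\nabla\beta,\qquad V|_{\partial\Omega}=0.$$
Where $V\ne0$ we have $(\Box+W)|V|\le0$. Hence $|V|\le L\sigma^3$ by (2).

Fix a collar of $\partial\Omega$ on which $\chi_a=0$. There $|V|$ is a subsolution of the heat equation, is at most $L\delta^3$, and vanishes initially and on $\partial\Omega$. Compare it with $L\delta^3$ times a fixed smooth nonnegative caloric function on the collar, equal to $0$ on $\partial\Omega$ and $1$ on the inner boundary. This gives $|\nabla V|\le C_\Omega L\delta^3$ on $\partial\Omega$, with $C_\Omega$ independent of $\delta$. Choose $\delta$ so that this is at most $1/a$.

*The tensor estimate.* Put
$$H=\tfrac12\mathcal L_Vg+\varepsilon(t)k,\qquad\varepsilon(t)=\kappa+(2+t)/a.$$
Then $H>0$ on the parabolic boundary. By (1) and (2), for large $a$,
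$$(\partial_t-\Delta_L+W)H=-\mathrm{sym}(dW\otimes V^\flat)+(a^{-1}+W\varepsilon)k\ge(a^{-1}-CLa^{-3})g>0.$$

Suppose $H$ first acquires a null vector $e_1$. Complete it to an orthonormal eigenbasis with eigenvalues $\mu_i\ge0$. At that point $\partial_tH(e_1,e_1)\le0$, while
$$\Delta_LH(e_1,e_1)=\Delta H(e_1,e_1)+2\sum_{i>1}\sec(e_1,e_i)\mu_i\ge0.$$
This is a contradiction, so $H>0$ throughout.

*The limit.* Let $a\to\infty$. We have $|V|\le8L$, and on each compact set $W$ is eventually a constant tending to zero. By local parabolic estimates, a subsequence of the fields $V$ converges smoothly on $M\times[0,T]$. The limit $V_\infty$ is a bounded solution of $\partial_tV=\Delta V+\mathrm{Ric}(V)$ with initial value $\nabla\beta$.

The field $\nabla P_{0,t}\beta$ is another such solution. Applying (MP) to $|V_\infty-\nabla P_{0,t}\beta|^2$ shows that they agree. Passing to the limit in $H>0$ proves the proposition. ∎

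Taking the trace and integrating in time gives
$$P_{s,t}\beta(x)\ge\beta(x)-\kappa(t-s)\Big(n+2\int_s^tR(x,t')\,dt'\Big).\tag{3}$$
By Toponogov's theorem, (3) applies to $\beta=(r^2-d_s(x,\cdot)^2)_+$ with $\kappa=2$. Letting $r\to\infty$, we obtain
$$P_{s,t}\big[d_s(x,\cdot)^2\big](x)\le2(t-s)\Big(n+2\int_s^tR(x,t')\,dt'\Big).\tag{4}$$
Both estimates involve the curvature only at the point $x$.

## 4. A confined harmonic map flow

Write $\tau(F)$ for the tension field of a map $F$.

**Proposition 4.** *Let $(M^n,g)$ and $(N^n,\hat g)$ be flows on $[s,T]$. Let $\hat u\ge0$ be smooth, proper and caloric on $N\times[s,T]$, and convex on each time slice. Let $f:(M,g(s))\to(N,\hat g(s))$ be smooth and 1-Lipschitz, with precompact image.*

*For every sufficiently large $c$ there is a smooth $F:M\times[s,T]\to N$ with $F_s=f$ such that, writing $w(x,t)=\hat u(F(x,t),t)$:*

1. *each $F_t$ is 1-Lipschitz, and $\Box|dF|^2\le-2|\nabla dF|^2$;*
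2. *$\partial_tF=\tau(F)$ wherever $w\le c$;*
3. *$w(t)\ge P_{s,t}w(s)$.*

*Proof.* Take $c$ larger than $\sup\hat u(f,0)$ and $\max_t\min_N\hat u(\cdot,t)$. By convexity, $\nabla\hat u\ne0$ on $\{\hat u\ge c\}$. By properness, we can choose a smooth convex nondecreasing $\Psi$, vanishing on $(-\infty,c]$, such that
$$\Psi'(\hat u)|\nabla\hat u|^2\ge\Delta\hat u\quad\text{on }\{\hat u\ge c+1\}.$$
We solve
$$\partial_tF=\tau(F)-\nabla(\Psi\circ\hat u)(F),\qquad F_0=f.\tag{5}$$
Property 2 is then immediate.

*A priori estimates.* Consider a solution with bounded $|dF|$ and precompact image. Choose orthonormal bases with $dF(e_i)=\sqrt{a_i}\,\hat e_i$ and $a_1\ge\dots\ge a_n\ge0$. Put $K_{ik}=\sec(\hat e_i,\hat e_k)\ge0$ and $K_{ii}=0$.

The Bochner formula for maps between Ricci flows ([BB]; [FLS, §3]) gives
$$\Box a_1\le2a_1\sum_kK_{1k}(a_k-1),\qquad
\Box|dF|^2\le-2|\nabla dF|^2+2\sum_{i,k}K_{ik}a_i(a_k-1),$$
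the first in the barrier sense. The extra term in (5) does not affect these inequalities, because it contributes $-2F^*\nabla^2(\Psi\circ\hat u)\le0$ to the evolution of $F^*\hat g$.

The $K_{ik}$ are bounded on the image. So $\Box(a_1-1)\le C(a_1-1)$ where $a_1>1$, and (MP) gives $a_1\le1$. Property 1 follows.

Next,
$$\Box w=\sum_i(1-a_i)\nabla^2\hat u(\hat e_i,\hat e_i)-\Psi'(w)|\nabla\hat u|^2.$$
This is nonpositive where $w\ge c+1$, so $w\le c+1$ by (MP). It is nonnegative where $w\le c$, and hence wherever $w<P_{0,t}w(0)$. Applying (MP) to $P_{0,t}w(0)-w$ gives property 3.

*Existence.* Let $Q\subset N$ be the projection of $\{\hat u\le c+1\}$, a compact set. It suffices to solve (5) for a uniform time, from any starting time and any smooth 1-Lipschitz map into $Q$. The estimates above then allow iteration.

Embed $N$ properly in $\mathbb R^m$, and let $\Pi$ be the nearest point projection near $Q$. Equation (5) becomes
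$$\Box F=-D^2\Pi_F(\nabla F,\nabla F)+Z(F,\nabla F,t).\tag{6}$$
Here $Z$ contains the drift and the difference between the connection of $\hat g(t)$ and the induced connection. Extend $Z$ off $N$ by evaluating it at $(\Pi F,D\Pi\nabla F)$, so that $Z\in T_{\Pi F}N$. Cut off all coefficients outside a neighbourhood of $Q$.

The right side $\mathcal N(F)$ of (6) is at most quadratic in $\nabla F$. By Lemma 1, the map
$$F\mapsto P_{0,t}f+\int_0^tP_{t',t}\,\mathcal N(F)(t')\,dt'$$
is a contraction, for a uniform time, on a ball for the norm $\sup|F|+\sup|\nabla F|$. Its fixed point is smooth by local regularity.

We check that it stays near $Q$. Since
$$\Box\big(P_{0,t}|f|^2-|P_{0,t}f|^2\big)=2|\nabla P_{0,t}f|^2\le C,$$
(MP) bounds this variance by $Ct$. Thus $P_{0,t}f$ lies within $C\sqrt t$ of $f(M)\subset Q$. The integral term is $O(t)$. So, for a uniform time, $F$ stays where the coefficients were not cut off.

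Finally, $\xi=F-\Pi F$ satisfies $\Box\xi=Z-D\Pi(\Box F)$, which is orthogonal to $\xi$. Hence $\Box|\xi|^2\le0$, and (MP) gives $\xi=0$. So $F$ maps into $N$ and solves (5). ∎

## 5. Proof of Theorem A

The metric $d_0$ is continuous and $d_0\ge d_t$. So it is proper and induces the manifold topology. In particular, $M$ and $N$ have the same dimension $n$. Midpoints and Toponogov's comparison pass to the limit, so $(M,d_0)$ is a geodesic space of nonnegative Alexandrov curvature.

### Step 1. Good points

By Bishop's inequality, $\mathrm{vol}_t(K)$ is bounded as $t\downarrow0$ for each compact $K$. Hence the increasing limit
$$d\mu_0=\lim_{t\downarrow0}d\mathrm{vol}_t=\exp\Big(\int_0^TR\,dt\Big)d\mathrm{vol}_T$$
is locally finite, and
$$\int_0^T\!\!\int_KR\,d\mathrm{vol}_t\,dt\le\mu_0(K)<\infty.\tag{7}$$
Call $x$ *good* if $\int_0^TR(x,t)\,dt<\infty$. Almost every point is good. If $M$ is noncompact and $x$ is good, (4) gives
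$$P_{s,t}\big[d_s(x,\cdot)^2\big](x)\le C_xt\qquad(0<s<t\le T).\tag{8}$$

### Step 2. Convex caloric exhaustions

We construct a proper $b\ge0$ on $M$ and a caloric $u$ on $M\times(0,T]$ such that
$$\nabla^2u\ge0,\qquad|\nabla u|\le1,\qquad u(\cdot,t)\downarrow b\ \text{ locally uniformly as }t\downarrow0.\tag{9}$$
We construct $\bar b$ and $\bar u$ on $N$ likewise, with $\bar b\circ\Phi=b$. If $M$ is compact, take all four functions to be zero.

Otherwise fix $p\in M$, and let $S_r=\{d_0(p,\cdot)=r\}$. For $s\ge0$ put
$$\beta_{r,s}=\frac1{2r}\big(r^2-d_s(\cdot,S_r)^2\big)_+.$$
This function has compact support. With respect to $d_s$ it is 1-Lipschitz and has Hessian at least $-1/r$ along geodesics.

Along a sequence $r_i\to\infty$, the functions $\beta_{r_i,0}$ converge locally uniformly to a $d_0$-convex $b\ge0$ with $b(p)=0$. On every ray $\gamma$ from $p$ we have $b(\gamma(\ell))=\ell$. An unbounded sublevel set of $b$ would contain such a ray by convexity. Hence $b$ is proper.

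Choose $s_i\downarrow0$ so that $\beta_{r_i,s_i}\to b$ locally uniformly, and put $u_i=P_{s_i,t}\beta_{r_i,s_i}$. These functions are 1-Lipschitz. At good points, (8) gives
$$|u_i(x,t)-\beta_{r_i,s_i}(x)|\le\sqrt{C_xt}.$$
So a subsequence converges smoothly on $M\times(0,T]$ to a caloric $u$, which is convex by Proposition 3.

At good points $u(x,t)\to b(x)$ as $t\downarrow0$. Since each $u(\cdot,t)$ is 1-Lipschitz for $d_0$, the convergence is locally uniform. Also $\partial_tu=\Delta u\ge0$. This proves (9). On $N$, use $\Phi(p)$ and the same radii $r_i$.

### Step 3. Approximate maps

Fix $T'<T$ and a large integer $j$, and put $\lambda_j=1-1/j$.

For each $s>0$ there is a $d_s$-nonexpanding retraction $\pi_s$ of $M$ onto $\{u(\cdot,s)\le j\}$. It is obtained as a subsequential long-time limit of the downward gradient flow of the convex function $(u(\cdot,s)-j)_+^3$. Its image lies in the compact set $K_j=\{b\le j\}$.

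We smooth $\Phi\circ\pi_s$ as in [FLS, §4]. Let $\iota$ be a Nash embedding of $(N,\bar g(1/j))$, and put $\psi=\iota\circ\Phi\circ\pi_s$. Then
$$|\psi(x)-\psi(y)|\le d_s(x,y)+\delta,\qquad\delta:=s+\max_{K_j\times K_j}(d_0-d_s).$$
For fixed $j$, we have $\delta\to0$ as $s\to0$.

For each unit vector $e$, the function $\langle e,\psi\rangle$ is within $\delta$ of the 1-Lipschitz function $\inf_y\{\langle e,\psi(y)\rangle+d_s(\cdot,y)\}$. The standard heat semigroup estimates for $\mathrm{Ric}\ge0$ therefore show that $e^{\delta\Delta_{g(s)}}\psi$ is $(1+\sqrt\delta)$-Lipschitz and lies within $\delta+\sqrt{2n\delta}$ of $\psi$.

Project back to $\iota(N)$, and choose $s=s_j<1/j$ small enough. We obtain smooth $\lambda_j^{-1/2}$-Lipschitz maps
$$f_j:(M,g(s_j))\to(N,\bar g(1/j))$$
with precompact images, such that $f_j\to\Phi$ locally uniformly.

For $t\in[s_j,T']$ define
$$\theta_j(t)=\frac1j+\frac{t-s_j}{\lambda_j},\qquad\hat g_j(t)=\lambda_j\bar g(\theta_j(t)),\qquad\hat u_j(t)=\bar u(\theta_j(t)).$$
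For large $j$ we have $\theta_j\le T$. Then $\hat g_j$ is a flow, $\hat u_j$ is caloric for it, and $f_j$ is 1-Lipschitz into $\hat g_j(s_j)$. Proposition 4, with some $c\ge j$, gives maps $F_j$ and functions $w_j=\hat u_j\circ F_j$.

We claim that for every compact $K\subset M$,
$$\limsup_{j\to\infty}\ \sup_{K\times[s_j,T']}(u-w_j)\le0.\tag{10}$$
This is trivial if $M$ is compact. Otherwise put $z_j=(u(s_j)-w_j(s_j))_+$. Then $z_j\to0$ locally uniformly, and $u-w_j\le P_{s_j,t}z_j$ by property 3.

Let $x$ be good. We have $z_j\le u(x,T)+d_{s_j}(x,\cdot)$ and $d_{s_j}\ge d_T$. So (8) gives, for every $r>0$,
$$P_{s_j,t}z_j(x)\le\sup_{B_T(x,r)}z_j+C_xT\Big(\frac{u(x,T)}{r^2}+\frac1r\Big).$$
Let $j\to\infty$ and then $r\to\infty$. This proves (10) at good points. The functions $u-w_j$ are uniformly $d_0$-Lipschitz in space, so (10) follows.

### Step 4. A surjective limit

Fix $y\in N$, and let $D=\{b<\bar u(y,T)+1\}$. This is a precompact open set containing $\Phi^{-1}(y)$. By (9) and (10), for large $j$,
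$$w_j>\bar u(y,T)\ge\hat u_j(y,t)\qquad\text{on }\partial D\times[s_j,T'].$$
Thus $F_j(\partial D,t)$ avoids $y$. By homotopy invariance of the mod 2 degree,
$$\deg_2(F_j(\cdot,t),D,y)=\deg_2(f_j,D,y)=\deg_2(\Phi,D,y)=1.$$
Hence $y\in F_j(D,t)$ for all $t\in[s_j,T']$.

Each $F_j(\cdot,t)$ is 2-Lipschitz from $d_0$ to $\bar d_T$. Therefore, for compact $K$, the sets $F_j(K\times[s_j,T'])$ lie in one compact subset of $N$. By property 2, $\partial_tF_j=\tau(F_j)$ on $K\times[s_j,T']$ for large $j$.

Interior parabolic estimates now give a subsequence converging smoothly on $M\times(0,T']$. The limit $F$ solves $\partial_tF=\tau(F)$ with respect to $g(t)$ and $\bar g(t)$, and
$$F_t\text{ is 1-Lipschitz and surjective},\qquad\bar u(F_t,t)\ge u(\cdot,t).\tag{11}$$

### Step 5. The initial value of $F$

Given a compact $K$, choose a cut-off $\phi=\eta(u)$ equal to $1$ on $K\times(0,T]$. Since $u\ge b$, its spatial support lies in a fixed compact set $K'$. Moreover,
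$$|(\partial_t+\Delta)\phi|=\big|2\eta'\partial_tu+\eta''|\nabla u|^2\big|\le C(\partial_tu+1),$$
and, because $\partial_tu\ge0$,
$$\int_0^T\!\!\int_{K'}\partial_tu\,d\mathrm{vol}_t\,dt\le\int_{K'}u(\cdot,T)\,d\mu_0<\infty.$$

By property 1, $q_j=n-|dF_j|^2$ takes values in $[0,n]$ and satisfies $\Box q_j\ge2|\nabla dF_j|^2$. Integrating against $\phi$ and using (7) gives
$$2\int_{s_j}^{T'}\!\!\int_K|\nabla dF_j|^2\le n\mu_0(K')+n\int_0^T\!\!\int_{K'}\big(|(\partial_t+\Delta)\phi|+R\big)\le C_K,$$
where the spatial integrals are with respect to $d\mathrm{vol}_t$.

On $K$ we have $|\partial_tF_j|\le\sqrt n\,|\nabla dF_j|$ for large $j$. Also $\hat g_j\ge\lambda_j\bar g(T)$ and $d\mathrm{vol}_t\ge d\mathrm{vol}_T$. Integrating in time, applying Cauchy–Schwarz and letting $j\to\infty$, we get
$$\int_K\bar d_T(F_t,\Phi)\,d\mathrm{vol}_T\le C_K'\sqrt t.\tag{12}$$

### Step 6. Rigidity

Fix $t\in(0,T']$ and $\ell>0$. Let $U=\{u(\cdot,t)<\ell\}$ and $\bar U=\{\bar u(\cdot,t)<\ell\}$. Both have finite volume. By (11), $\bar U\subset F_t(U)$, so
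$$\mathrm{vol}_{\bar g(t)}\bar U\le\int_U|\det dF_t|\,d\mathrm{vol}_t\le\mathrm{vol}_{g(t)}U.$$
Steps 3–4, applied to $\Phi^{-1}$ with the same $u$ and $\bar u$, give the opposite inequality. Thus $|\det dF_t|=1$ on $U$, and hence on $M$, since $\ell$ is arbitrary.

Being 1-Lipschitz, $F_t$ is therefore a local isometry. So $\partial_tF=\tau(F)=0$, and (12) forces $F_t=\Phi$. Letting $T'\uparrow T$ proves Theorem A. ∎

## 6. Proof of Theorem C

We show that the flow is a locally smooth limit of bounded curvature flows. We use two known estimates.

**(L)** ([La, Lemma 3.4] and [ST, Lemma 2.3].) Given $n$ and $v>0$, there are $\tau,C,v'>0$ with the following property. If a complete Ricci flow on $[0,S)$ has $K^{\mathbb C}\ge0$ and $\mathrm{vol}_0B_0(x,1)\ge v$, then
$$|\mathrm{Rm}|(x,t)\le C/t,\qquad\mathrm{vol}_tB_t(x,1)\ge v'\qquad\text{for }0<t<\min(\tau,S).$$

**(Ch)** ([C, Corollary 3.2].) Suppose that on a precompact ball $B_0(x,r)$ we have $|\mathrm{Rm}|\le r^{-2}$ initially and $|\mathrm{Rm}|\le A/t$ afterwards. Then $|\mathrm{Rm}|(x,t)\le C(n,A)r^{-2}$.

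**Reductions.** The compact case is in [H, B1], so let $M$ be noncompact. Replacing $M$ by $M\times\mathbb R$, we may assume it has one end. It suffices to prove the inequalities on each $[t_0,t_1]\subset(0,T)$, with $t-t_0$ in place of $t$.

After shifting time, the flow is therefore smooth on $[0,T]$. Step 2 of §5, applied from an earlier time, gives a smooth proper convex $u_0\ge0$ on $(M,g(0))$. Its high level sets are regular, and they are connected because $M$ has one end.

**Approximating flows.** We adapt the graph construction of [CW]. Let $\psi:(-\infty,1)\to[0,\infty)$ be smooth, convex and nondecreasing, with $\psi=0$ on $(-\infty,0]$ and $\psi(r)=-\log(1-r)+\mathrm{const}$ near $1$. Let $M_j\subset M\times\mathbb R$ be the graph of $\psi(u_0-j)$ over $\{u_0<j+1\}$.

The induced metric equals $g(0)$ on $\{u_0\le j\}$. It has $K^{\mathbb C}\ge0$ by convexity and the Gauss equation. The end of $M_j$ converges smoothly to the cylinder over $\{u_0=j+1\}$. So $M_j$ is complete, has bounded curvature, and has cross-sections of bounded diameter.

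Let $g_j(t)$, $t\in[0,T_j)$, be Shi's maximal solution [S], which has bounded curvature on compact time intervals. It preserves $K^{\mathbb C}\ge0$ [BS] and satisfies the Harnack inequality of [B1]. If $g(0)$ has nonnegative curvature operator, so does $g_j(t)$, and [H] applies. It remains to prove that $g_j\to g$ locally smoothly on $M\times[0,T]$. Fix $p\in M$.

**Claim.** *Let $0<S\le T$ and $v>0$. Suppose that for large $j$ and all $t<\min(S,T_j)$, the unit $g_j(t)$-ball at $p$ has volume at least $v$. Then $T_j>S$ for large $j$, and $g_j\to g$ locally smoothly on $M\times[0,S]$.*

*Lifespan.* Fix $j$. There is $D$ such that every point of $M_j$ is within $g_j(0)$-distance $D$ of every proper curve from $p$, since such a curve meets every cross-section. The same holds for $g_j(t)\le g_j(0)$.

Work at a time $t<\min(S,T_j)$, and let $\gamma$ be a ray from $p$. Every $z\in M_j$ is then within $2D$ of $\gamma(d(p,z))$.

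Given $x$, put $r=d(p,x)$. Consider the midpoints of minimizing geodesics from $\gamma(2r)$ to points of $B(p,1)$. By the Bishop–Gromov Jacobian comparison, they fill a set of volume at least $2^{-n}v$. Their distances from $p$ lie in $[r-2,r+2]$, so they are within $4D+2$ of $x$.

By Bishop–Gromov, all unit balls thus have volume bounded below, independently of $x$ and $t$. If $T_j\le S$, then (L), started shortly before $T_j$, bounds the curvature up to $T_j$. This contradicts maximality.

*A limit.* For $x$ in a compact set $K$, the distances $d_{g_j(t)}(p,x)$ are bounded independently of $j$ and $t$. Bishop–Gromov and (L) give $|\mathrm{Rm}_{g_j}|\le C_K/t$ on $K\times(0,S]$.

By (Ch), the curvature is then locally bounded up to $t=0$, uniformly in $j$. Shi's local derivative estimates give a subsequence converging locally smoothly on $M\times[0,S]$. The limit $g_\infty$ is a Ricci flow with $\sec\ge0$ and $g_\infty(0)=g(0)$.

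*Completeness of the limit.* Let $\beta_i=\beta_{r_i,0}\to b$ be the functions of Step 2 for $(M,g(0))$. For fixed $i$ and large $j$, the function $\beta_i$ is 1-Lipschitz on $(M_j,g_j(0))$ and has Hessian at least $-1/r_i$.

Let $h$ be its heat evolution along $g_j$. By (3), (4) and the local curvature bounds,
$$h(x,t)\ge\beta_i(x)-C_x/r_i,\qquad h(p,t)\le C,$$
with $C_x$ and $C$ independent of $i$ and $j$. Since $h$ is 1-Lipschitz, every fixed curve from $p$ to $x$ has $g_j(t)$-length at least $\beta_i(x)-C_x/r_i-C$. Letting $j\to\infty$ and then $i\to\infty$ gives
$$d_{g_\infty(t)}(p,x)\ge b(x)-C.$$
As $b$ is proper, $g_\infty(t)$ is complete. Theorem A now gives $g_\infty=g$. This holds for every subsequential limit, which proves the Claim.

**Conclusion.** Put $v=\frac12\min_{t\in[0,T]}\mathrm{vol}_tB_t(p,1)$, computed for $g$, and take $\tau,v'$ from (L). Suppose $g_j\to g$ on $M\times[0,S]$, as is true for $S=0$.

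For large $j$, the unit balls at $p$ then have volume at least $v$ on $[0,S]$. By (L), they have volume at least $\min(v,v')$ for $t<\min(S+\tau,T_j)$. The Claim extends the convergence to $[0,\min(S+\tau,T)]$. After finitely many steps it holds on $[0,T]$, and the Harnack inequalities pass to the limit. ∎
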